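# Approximating Undirected Telephone Broadcast and Multicast within $O(\log^{1/2+\epsilon}k)$

Claude

*Autonomous unpublished manuscript*

## Abstract

In telephone multicast, a source in an undirected $n$-vertex graph must send a message to $k$ terminals, and every informed vertex can call one neighbour per round. Telephone broadcast, also known as minimum broadcast time, is the case in which all vertices must be informed. Since 2003, the best polynomial-time approximation ratio for the number of rounds has been the $O(\log k/\log\log k)$ of Elkin and Kortsarz.

For every fixed $\epsilon>0$, we give a randomized polynomial-time algorithm with ratio $O(\log^{1/2+\epsilon}k)$. In particular, minimum broadcast time on general graphs can be approximated within $O(\log^{1/2+\epsilon}n)$.

The algorithm merges terminals in phases that are mostly much shorter than an optimal schedule. It is guided by vertex weights that decay exponentially with the time at which a vertex is informed, and it learns these weights from its own failures.

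## 1 Introduction

The telephone model is the standard model for spreading a message when every processor can send only one copy at a time. We are given a connected undirected graph $G=(V,E)$ with $n$ vertices, a source $s$, and a set $K\subseteq V\setminus\{s\}$ of $k\ge2$ *terminals*. At the start, $s$ is the only *informed* vertex. A round consists of calls along a matching, each from an informed vertex to a neighbour, which then becomes informed. *Telephone multicast* asks for a schedule that informs $K$ in the least number of rounds, denoted $\mathrm{OPT}$. *Telephone broadcast* is the case $K=V\setminus\{s\}$.

Kamali and Seyed-Javadi [KS26] recently improved the polynomial-time ratio for the directed version of multicast from $\widetilde O(\sqrt k)$ to $O(k^\epsilon)$. Their point of comparison is the undirected problem, where Elkin and Kortsarz [EK06b] obtained the ratio $O(\log k/\log\log k)$. That bound first appeared in 2003, and current work still cites it as the best known, even for broadcast [EGH+25, BFV26, FH26].

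The algorithms behind the logarithmic bounds repeatedly replace groups of terminals by single representatives. Each phase takes $O(\mathrm{OPT})$ rounds and divides the number of terminals by a constant, or by a power of $\mathrm{OPT}$. When $\mathrm{OPT}$ is polylogarithmic, nearly $\log k$ such phases are needed. We show that all but about $\sqrt{\log k}$ of them can be replaced by much shorter ones.

### 1.1 Our results

Our main result is an algorithm named LevelClimb.

**Theorem 1.1.** *For every fixed integer $p\ge3$, the randomized algorithm LevelClimb runs in expected time $n^{O(p)}$ and returns a feasible multicast schedule. With probability at least $1-1/n$, the schedule has length $O(\log^{1/2+2/p}k)\cdot\mathrm{OPT}$.*

The theorem also applies to *telephone gossip*. There every vertex has its own message, a call exchanges everything that its two ends know, and all vertices must learn all messages.

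**Corollary 1.2.** *For every fixed $\epsilon>0$, randomized polynomial-time algorithms achieve the following ratios on undirected graphs:*

*(a) $O(\log^{1/2+\epsilon}k)$ for telephone multicast;*

*(b) $O(\log^{1/2+\epsilon}n)$ for telephone broadcast and telephone gossip.*

| Problem | This paper | Previously |
|---|---|---|
| Multicast | $O(\log^{1/2+\epsilon}k)$ | $O(\log k/\log\log k)$ [EK06b] |
| Broadcast, gossip | $O(\log^{1/2+\epsilon}n)$ | $O(\log n/\log\log n)$ [EK06b] |

*Table 1: Polynomial-time ratios on general undirected graphs.*

**Limitations.** The algorithm solves linear programs, and both the hidden constant and the exponent of the running time grow as $\epsilon$ decreases. It uses edges in both directions, so it gives no bound for digraphs.

**Organization.** Section 2 explains the ideas, and Section 3 fixes parameters and tools. Section 4 describes a procedure that finds trees with many prescribed vertices, and Section 5 describes LevelClimb. Section 6 lists open problems. Appendices A, B and C contain the proofs for Sections 3, 4 and 5.

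### 1.2 Related work

**Telephone broadcast and multicast.** Broadcast is NP-hard in general and easy on trees [SCH81]. Kortsarz and Peleg [KP95] gave schedules of length $2\,\mathrm{OPT}+O(\sqrt n)$. Ravi [Rav94] obtained the first polylogarithmic ratio by repeatedly pairing terminals along short paths of low congestion. Bar-Noy, Guha, Naor and Schieber [BGNS00] improved the ratio to $O(\log k)$, and Elkin and Kortsarz [EK06b] to $O(\log k/\log\mathrm{OPT})$. Achieving the ratio $3-\epsilon$ is NP-hard [EK05].

Our halving step is a version of Ravi's pairing. Packing disjoint trees with many terminals, and then exploiting the maximality of the packing, is an idea from [EK06a, HKR26].

**Degree-bounded trees in metrics.** Könemann, Levin and Sinha [KLS05] gave an $O(\sqrt{\log n})$ approximation for the degree-bounded minimum-diameter spanning tree of a metric. They also balance many short hops against few long ones. In a metric, different hops do not interfere with each other. In a graph they compete for intermediate vertices, and most of our work goes into controlling this competition.

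**General techniques.** We use the rounding method of [BF81, KLR+87] and the packet routing theorem of [LMR94, LMR99]. Our outer loop follows the round-or-cut paradigm [CFLP00], with the relaxation method [Agm54] in place of the ellipsoid method. As in [KS26], we control vertex loads with an exponential potential that acts as a pessimistic estimator [Rag88]. Exponential discounting by arrival time appears as an objective function in [BCK+07].

## 2 Technical overview

Let $B\approx\sqrt{\log k}$ and $L\approx\mathrm{OPT}/B$. Up to factors $\log^\epsilon k$, which we ignore in this section, we can afford $\log k$ phases of $L$ rounds and $B$ phases of $\mathrm{OPT}$ rounds.

We build the schedule from its end. *Tokens* mark the vertices that the earlier, still unbuilt part of the schedule has to inform. Initially every terminal holds a token.

### 2.1 Merging and climbing

Suppose that a tree contains $2^a$ tokens and can be informed in about $aL$ rounds. Replacing these tokens by one of them costs $L$ rounds per halving, which is within our budget. We greedily pack such trees for $a=1,2,4,\dots,B$. A token that can be routed to a packed tree in about $aL$ rounds is absorbed as well.

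Some tokens cannot be treated in this way, for example because their paths meet only at a vertex of very large degree. We therefore give each vertex a weight between roughly $2^{-B}$ and $1$. A token may *climb* to a vertex that is $2^\Delta$ times heavier than its current one, provided that it first survives about $\Delta$ classical halving phases. These phases are long, but a token can take part in only about $B$ of them. Since few climbing tokens survive, the path of a climb needs only a $2^{-\Delta}$ share of the usual capacity.

### 2.2 Finding the weights

Suitable weights exist. If an optimal schedule informs $v$ in round $\tau(v)$, give $v$ the weight $2^{-\lambda\lfloor\tau(v)/L\rfloor}$, where $\lambda=\log^{O(\epsilon)}k$. Let each token on the optimal tree walk towards the source until it meets a packed tree or a sufficiently heavy vertex. Because the packings are maximal, the number of tokens that cross an edge grows at most exponentially with the distance they have walked. The discount cancels this growth, and every vertex gets a discounted load of $O(L)$.

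The algorithm starts from arbitrary weights. If at some step its tokens cannot be routed, the argument above and linear programming duality give a hyperplane that separates its weights from the ideal ones. It then corrects its weights and starts again.

### 2.3 Finding the trees

We cannot test whether a packing is maximal, and a weak substitute suffices. Whenever some tree of height $aL$ and small degree contains $2^{\lambda a/5}$ tokens, we must find a fast tree with just $2^a$ of them.

We spend this surplus on *brooms*. A broom consists of a shallow tree, its *handle*, and many disjoint fast trees attached to it, its *bristles*. Handles of different brooms are disjoint, while their bristles may overlap. Each broom has so many bristles that we can later choose disjoint ones greedily.

A maximal family of handles meets the unknown large tree in many places. Hence a random vertex from each handle gives a new instance of the same problem, located higher in the unknown tree. The distances spent on successive instances telescope.

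## 3 Preliminaries

Logarithms have base 2, and hidden constants may depend on $p$, except in the exponent of $n^{O(p)}$. When building a schedule, we only ensure that callers are informed and make at most one call per round. To turn each round into a matching, drop the calls to informed vertices and keep one call to each newly informed vertex.

**Trees.** A rooted tree *has time $q$* if its root can inform it within $q$ rounds along its edges. Any other vertex of the tree can then inform it within $2q$ rounds. We use two standard facts.

- A tree of height $r$ with $m$ leaves has time $r+m$ [EK06a, Lemma 1.1].
- Suppose that a schedule of length at most $q$ starts at $u$ and informs $m\ge1$ given vertices. Keeping the first call to each vertex and pruning gives a tree of time $q$, rooted at $u$, that contains the given vertices and has at most $m(q+1)$ vertices.

Fix an optimal schedule and its tree $T^*$. Let $\tau(v)$ be the round in which it informs $v\in V(T^*)$, with $\tau(s)=0$. The height of $T^*$ and the number of children of each vertex are at most $\mathrm{OPT}$. Also $\mathrm{OPT}\ge\log k$.

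**A fallback schedule.** A shortest-path tree from $s$ to $K$ has time $\mathrm{OPT}+k$. This proves Theorem 1.1 when $\mathrm{OPT}\ge k$, and when $k$ is below a constant depending on $p$. From now on $k$ is large, and $\theta$ is an integer guess for $\mathrm{OPT}$ with $\log k\le\theta<k$. We skip the guess if some terminal has distance more than $\theta$ from $s$. Otherwise we delete all vertices at distance more than $\theta$ from $s$. For $\theta=\mathrm{OPT}$, this preserves $T^*$.

**Parameters.** Let $B$ be the least power of two with $B^2\ge\log k$. The *scales* are the numbers $a=1,2,4,\dots,B$. Put
$$
L=\lceil\theta/B\rceil,\qquad b=\lceil B^{1/p}\rceil,\qquad \mu=30pb^2,\qquad \lambda=4\mu+3,
$$
$$
\Phi=\lambda B,\qquad \nu=\log B+2,\qquad \sigma=2\nu .
$$
Since $B^2<4\log k\le4\theta$ and $\Phi=O(\log^{1/2+1/p}k)$, for large $k$ we have
$$
\theta\le BL\le2\theta,\qquad B<4L,\qquad \Phi\le\log k,\qquad \nu\le b. \tag{1}
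$$
In particular, $L$ tends to infinity with $k$.

**Three tools.** The first two lemmas turn fractional routings into schedules. The third is the classical halving phase.

**Lemma 3.1** (after [BF81, KLR+87]). *Suppose that each of several items has an explicitly given probability distribution over options. Each option puts nonnegative loads on the vertices, with total at most $q$. In polynomial time one can choose one option per item so that the load of every vertex exceeds its expected load by at most $2q$.*

**Lemma 3.2** (routing). *Let $Z,X\subseteq V$, and let $\ell$ be given. Suppose that every $x\in X$ has a distribution over paths from $Z$ to $x$ with at most $\ell$ edges, and that every vertex lies on at most $C$ of these paths in expectation. In expected polynomial time one can find a schedule of length $O(C+\ell)$ in which $Z$ informs $X$. Neither $C$ nor the distributions need be given.*

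**Lemma 3.3** (halving, after [Rav94, BGNS00]). *Given $X\subseteq K$, one can find disjoint pairs in $X$ with the following property. For every choice of one vertex from each pair, one can find a schedule in which $s$ and the chosen vertices inform $X$. Its length is $O(\theta)$ if $\theta\ge\mathrm{OPT}$. Both computations take expected polynomial time.*

We solve linear programs over paths by applying the ellipsoid method to the dual. The separation problem is always to find a cheapest path with a bounded number of edges, under nonnegative vertex prices. This gives optimal primal and dual solutions of polynomial size.

## 4 Finding trees with many prescribed vertices

### 4.1 Witnesses

**Definition 4.1.** Let $H$ be a subgraph of $G$ and $Y\subseteq V$. An *$(r,M)$-witness for $Y$ in $H$* is a rooted tree in $H$ that has height at most $r$, has at most $\theta$ children at every vertex, and contains at least $M$ vertices of $Y$.

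Let $M_1=2$, and let $M_a=2^{\mu a}$ for the scales $a\ge2$.

**Lemma 4.2.** *There is a randomized procedure FindTree$(H,Y,a)$ that runs in time $n^{O(p)}$ and either fails or returns a tree in $H$ of time $O(abL)$ with at least $2^a$ vertices of $Y$. If $H$ contains an $(aL,M_a)$-witness for $Y$, it fails with probability at most $e^{-n}$.*

We say that a call *errs* if it fails although the required witness exists.

### 4.2 The recursive procedure

For $0\le j\le p$ and real $0<r\le BL$, let
$$
m_j=L^{b^j},\qquad N_j=m_j^{\,1+29jb},\qquad q_j(r)=10^j(r+b^jL),\qquad D=L^3.
$$
Then $m_j=m_{j-1}^b$ and $N_j=(m_j^{29}N_{j-1})^b$ for $j\ge1$. By (1) and $b^p\le2^pB$, each of $\theta$, $r$ and $q_j(r)$ is $O(L^2)$, and so is at most $D-1$.

FindTree is based on a procedure $\mathrm{Grow}_j(H,Y,u,r)$ with the following guarantee.

**Lemma 4.3.** *$\mathrm{Grow}_j(H,Y,u,r)$ runs in time $n^{O(j+1)}$. It either fails or returns a tree in $H$, rooted at $u$, that has time $q_j(r)$, has at most $m_jD$ vertices, and contains at least $m_j$ vertices of $Y$. If $H$ contains an $(r,N_j)$-witness for $Y$ rooted at $u$, it fails with probability at most $e^{-n}$.*

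The procedure $\mathrm{Grow}_0$ looks for $L$ vertices of $Y$ within distance $r$ of $u$ in $H$. If they exist, it returns a breadth-first tree pruned to them.

For $j\ge1$, let $R=m_jD$. The procedure $\mathrm{Grow}_j$ makes $kn$ independent *trials*. A trial sets $Y_0=Y$ and runs the following *stage* for $i=1,\dots,b$.

1. Choose $r_i$ uniformly from $\{r/b,2r/b,\dots,r\}$, and set $Z=\emptyset$.
2. Process the vertices $v$ of $H$ in any order, skipping those already in $Z$.
   - Set $F=\emptyset$.
   - Call $\mathrm{Grow}_{j-1}(H-F,Y_{i-1},u',r_i)$ for each $u'\notin F$ within distance $r_i$ of $v$ in $H-Z$. If some call succeeds, declare one returned tree a *bristle* of $v$ and add its vertices to $F$. Repeat until $v$ has $R$ bristles or all calls fail.
   - If $v$ has $R$ bristles, take a breadth-first tree of $H-Z$ from $v$ and prune it to their roots. This is the *handle* of $v$. Add its vertices to $Z$.
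3. From each handle, independently choose a uniformly random vertex as its *representative*. Let $Y_i$ be the set of representatives.

The trial *succeeds* if $\sum_ir_i\le3r$ and some vertex of $Y_b$ is within distance $r$ of $u$ in $H$. Appendix B shows how to assemble the required tree from a successful trial. If no trial succeeds, $\mathrm{Grow}_j$ fails.

## 5 Multicast on general undirected graphs

### 5.1 Levels, tokens and options

A *weight vector* is a point of the box
$$
\mathcal Q=\{y\in[0,1]^V:\ y_x\ge2^{-\Phi}\text{ for all }x\in K\}.
$$
For $v\ne s$, the *level* $\mathrm{lev}(v)$ is the largest $i\in\{0,\dots,\Phi\}$ with $y_v\le2^{-i}$. We set $\mathrm{lev}(s)=-B-1$. Thus heavier vertices have smaller levels.

The procedure Sweep$(y)$ starts with the empty schedule and extends it only by prepending rounds. It creates one token for each terminal and never creates another. Each token has:

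- an *anchor*, the terminal for which it was created;
- a *home*, initially its anchor;
- a *link*, a walk from its anchor to its home.

A token is *active*, *waiting* at some scale, or *climbing*. Initially all tokens are active, and $Y$ always denotes the current set of homes of active tokens. For each scale $a$, Sweep keeps a family $\mathcal F_a$ of vertex-disjoint trees, initially empty. Trees of different scales may overlap.

**Definition 5.1.** An active token with home $w$ has *options* of the following $\nu$ types.

- For each scale $a$, a *waiting option of scale $a$* is a path with at most $aL$ edges from $w$ to a vertex of $V(\mathcal F_a)$. It puts load $1$ on each of its vertices.
- A *climbing option* is a path from $w$ to a *target* $z$ such that $\Delta=\mathrm{lev}(w)-\mathrm{lev}(z)\ge1$ and the path has at most $\Delta L$ edges. It puts load $2^{-\Delta}$ on each of its vertices. We call $\Delta$ its *gain*.

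A shortest path to $s$ is always a climbing option, because it has at most $\theta\le BL$ edges.

A token that takes a climbing option starts a *climb* with a *counter* equal to $\sigma\Delta$. The climb is *completed* when its counter reaches $0$, and it is *aborted* if the token is deleted before then. We control the congestion of the links with the potential
$$
\Psi=\sum_{v\in V}\psi_v,\qquad \psi_v=\prod\bigl(1+2^{-\text{counter}}\bigr),
$$
where the product is over all ongoing and completed climbs whose paths contain $v$.

### 5.2 One sweep

Sweep performs steps $t=1,2,\dots$ until no token is left. At the start of a step, if several active tokens share a home, it deletes all but one of them. The step then has four parts.

1. **Pack.** For each scale $a$, call FindTree$(G-V(\mathcal F_a),Y,a)$ repeatedly until it fails. After each successful call, add the tree to $\mathcal F_a$ and let $2^a$ active tokens on it wait at scale $a$. Among these, one whose home has the least level is the *leader* of the tree.

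2. **Route.** Solve the linear program that asks for a distribution over options for each remaining active token, such that every vertex has expected total load at most $8L$. If it is infeasible, stop: the sweep is *stuck*. Otherwise, let each token choose a type of probability at least $1/\nu$, and condition its distribution on this type. A token that chose scale $a$ now waits at scale $a$. The other tokens choose climbing options by Lemma 3.1 and start their climbs.

3. **Merge.** For each scale $a$ that divides $t$, prepend the following schedule. First the homes of the leaders inform the trees of $\mathcal F_a$. Then these trees inform the homes of all tokens waiting at scale $a$, by Lemma 3.2 with $\ell=aL$. Make these leaders active, delete the other tokens waiting at scale $a$, and empty $\mathcal F_a$.

4. **Thin.** If $B$ divides $t$, do the following.
   - (a) Prepend a schedule in which the anchors of the climbing tokens inform their homes.
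   - (b) Repeat the following $\sigma$ times. Apply Lemma 3.3 to the anchors of the climbing tokens, and delete the climbing tokens that are left unpaired. For each pair in turn, delete one token and decrease the counter of the other by $1$, choosing the alternative that makes $\Psi$ smaller. Prepend the schedule of Lemma 3.3 for the surviving anchors.
   - (c) For every climb that has just been completed, append its path to the link of its token and make its target the new home. Prepend a schedule in which the homes of all survivors of (b) inform their anchors. A token that has just completed a climb is deleted if its home is $s$, and otherwise becomes active.

The schedules in (a) and (c) come from Lemma 3.2 with $\ell=4\lambda\theta$, and the links certify that suitable paths exist. All counters are multiples of $\sigma$ when Thin starts, so a counter can reach $0$ only in the last repetition of (b).

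**Lemma 5.2.** *Sweep performs at most $3\lambda B^2$ steps. If it is not stuck, it returns a feasible schedule. For $\theta=\mathrm{OPT}$, this schedule has length $O(\lambda^2B\theta)$.*

### 5.3 The main algorithm

For $\theta=\mathrm{OPT}$, define the *ideal weights*
$$
\chi_v=2^{-\lambda\lfloor\tau(v)/L\rfloor}\quad\text{for }v\in V(T^*),\qquad \chi_v=0\quad\text{otherwise}.
$$
Since $\tau(v)\le BL$, we have $\chi\in\mathcal Q$.

**Lemma 5.3.** *If Sweep$(y)$ is stuck, one can compute in polynomial time a vector $g\in\mathbb Q^V$, of bit size polynomial in $n$, with $\|g\|_2\le4k^2$ and $g\cdot y\ge1$. If $\theta=\mathrm{OPT}$ and no call of FindTree erred, then $g\cdot\chi\le0$.*

LevelClimb tries every guess $\theta$. For each guess it starts from $y=(1,\dots,1)$ and runs up to $17nk^4$ sweeps. After a stuck sweep, it replaces $y$ by the point of $\mathcal Q$ nearest to $y-g/\|g\|_2^2$. When a sweep returns a schedule, it moves to the next guess. Its output is the shortest schedule found, including the fallback.

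## 6 Open problems

The main question is whether the ratio $O(\log^\epsilon k)$ can be achieved in polynomial time for every fixed $\epsilon>0$. Our exponent $1/2$ comes from balancing the $B$ long phases spent on climbs against $\log k$ merging phases of length $\mathrm{OPT}/B$. An improvement along these lines would have to let a token cross many levels in one long phase.

The additional factor $\log^\epsilon k$ is mainly due to Lemma 4.2. A polynomial-time version of that lemma with both $b$ and $\mu$ replaced by powers of $\log\log k$ would give the ratio $\sqrt{\log k}\,(\log\log k)^{O(1)}$. It would also be useful to have a deterministic algorithm.

## A Proofs for the preliminaries

*Proof of Lemma 3.1.* Treat the probabilities as variables, and suppose that $m>0$ of them are fractional. An item with a fractional variable has at least two, so there are at most $m/2$ such items.

Call a vertex *critical* if the loads that the fractional options put on it, each counted in full, sum to more than $2q$. Fewer than $m/2$ vertices are critical. Hence there is a nonzero direction, supported on the fractional variables, that preserves the total probability of every item and the expected load of every critical vertex. Move in this direction until a variable becomes integral, and repeat.

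The expected load of a vertex is unchanged while the vertex is critical. Afterwards it can increase by at most $2q$ in total. ∎

*Proof of Lemma 3.2.* Find distributions with the least $C$ by linear programming. By Lemma 3.1, choose one path for each $x$ so that every vertex lies on at most $C+2(\ell+1)$ paths.

We use the following theorem [LMR94, LMR99]. Suppose that packets are given simple paths of length at most $d$ in a digraph, and that each arc lies on at most $c$ paths. Then the packets can be delivered in $O(c+d)$ steps, with at most one packet crossing each arc per step. A randomized polynomial-time algorithm finds such a schedule with high probability. Since its output can be checked, repetition finds one in expected polynomial time.

Replace each vertex $v$ by an arc $v^-v^+$, and each edge $uv$ by the arcs $u^+v^-$ and $v^+u^-$. Apply the theorem to the images of the chosen paths. Whenever a packet crosses $v^-v^+$, let $v$ call the next vertex on the path of that packet, if there is one. Every caller is then informed and makes at most one call per round. ∎

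*Proof of Lemma 3.3.* Greedily choose a maximal family of vertex-disjoint paths, each with at most $2\theta$ edges and with two distinct ends in $X$. Their ends form the pairs. Let $Z$ consist of $s$ and all vertices of these paths. The chosen ends inform $Z$ within $2\theta$ rounds. Then $Z$ informs $X$ by Lemma 3.2 with $\ell=\theta$, which applies because every vertex is within distance $\theta$ of $s$.

Suppose that $\theta\ge\mathrm{OPT}$. For $x\in X$, follow $T^*$ from $x$ towards $s$ until the first vertex of $Z$. If two of these paths shared a vertex outside $Z$, their starting points would be joined in $G-Z$ by a path with at most $2\theta$ edges, contrary to maximality. So a vertex outside $Z$ lies on at most one of them. A vertex of $Z$ lies on at most one for each of its children, and possibly on its own trivial path. Hence Lemma 3.2 applies with $C=\theta+1$. ∎

## B Finding trees with many prescribed vertices

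We first record a counting fact. The subtree of a vertex includes the vertex itself.

**Lemma B.1.** *Let $W$ be a rooted tree whose height and numbers of children are at most $D-1$. Let $X\subseteq V(W)$ and $1\le M\le|X|$. Then there are at least $|X|/(D^2M)$ vertices of equal depth, each with at least $M$ members of $X$ in its subtree.*

*Proof.* Call a vertex *rich* if its subtree contains at least $M$ members of $X$. The root is rich. So every member of $X$ either is rich or lies in the subtree of a non-rich child of a rich vertex. Each rich vertex accounts in this way for at most $1+(D-1)M\le DM$ members of $X$. Hence at least $|X|/(DM)$ vertices are rich, and they have at most $D$ different depths. ∎

*Proof of Lemma 4.3.* We use induction on $j$. For $j=0$ we have $m_0=N_0=L$, and the returned tree has height at most $r$ and at most $L$ leaves. All claims follow.

Let $j\ge1$. A stage makes at most $n^4$ recursive calls, which gives the running time.

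*Assembling the tree.* Consider a successful trial. Let $u$ inform one vertex of $Y_b$ within $r$ rounds. For $i=b,b-1,\dots,1$, suppose that $m_{j-1}^{b-i}$ vertices of $Y_i$ are informed. They represent distinct handles of stage $i$.

We choose one bristle for each of these handles in turn, disjoint from the bristles already chosen for this value of $i$. The bristles already chosen have fewer than $m_{j-1}^{b-1}\cdot m_{j-1}D=R$ vertices in total. The current handle has $R$ disjoint bristles, so one of them is available.

The handles of a stage are disjoint and have height at most $r_i$. Hence the representatives can inform the roots of the chosen bristles within $2r_i$ rounds. The bristles are informed in $q_{j-1}(r_i)$ further rounds, and together they contain $m_{j-1}^{b-i+1}$ distinct vertices of $Y_{i-1}$.

In the end $m_j$ vertices of $Y$ are informed. The number of rounds is at most
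$$
r+\sum_{i=1}^b\bigl(2r_i+q_{j-1}(r_i)\bigr)\le 7r+10^{j-1}(3r+b^jL)\le q_j(r).
$$
Keeping first calls and pruning gives a tree with at most $m_j(q_j(r)+1)\le m_jD$ vertices.

*Tracking a witness.* Now let $W$ be an $(r,N_j)$-witness rooted at $u$. Put $\Lambda=2D^5R^3N_{j-1}$. Then
$$
\Lambda=2L^{24}m_j^3N_{j-1}\le m_j^{28}N_{j-1},
$$
so $N_j\ge4\Lambda^b$.

During a trial we try to maintain sets $X_i\subseteq Y_i\cap V(W)$ and numbers $d_i\le r$ such that $|X_i|\ge4\Lambda^{b-i}$ and all members of $X_i$ have depth at most $d_i$ in $W$. We start with $X_0=Y\cap V(W)$ and $d_0=r$.

Given $X_{i-1}$, apply Lemma B.1 twice. Both applications are valid because $|X_{i-1}|\ge4\Lambda$. We obtain:

- a set $U_i$ of at least $|X_{i-1}|/(D^2N_{j-1})$ vertices of a common depth $d_i$, each with at least $N_{j-1}$ members of $X_{i-1}$ in its subtree;
- a set $V_i$ of at least $|U_i|/(D^2R^2)$ vertices of a common depth $f_i\le d_i$, each with at least $R^2$ members of $U_i$ in its subtree.

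These sets are fixed before stage $i$ makes any random choice. With probability $1/b$, the radius $r_i$ is the least of its possible values that is at least $d_{i-1}-f_i$. Given this, no recursive call of the stage errs with probability at least $1-n^4e^{-n}\ge1/2$. Assume that both events occur.

*The handles meet the witness.* We claim that the subtree of every $v\in V_i$ contains a vertex of depth at most $d_i$ that lies on a handle of stage $i$.

Suppose not. Then $v$ is not skipped. When it is processed, at least $R^2$ members $u'$ of $U_i$ are within distance $d_i-f_i\le r_i$ of $v$ in $H-Z$. Cut their subtrees off below depth $d_{i-1}$. The results are disjoint $(r_i,N_{j-1})$-witnesses for $Y_{i-1}$.

While $v$ has fewer than $R$ bristles, we have $|F|<R\,m_{j-1}D\le R^2$. So one of these witnesses lies in $H-F$, and another bristle is found. Thus $v$ gets a handle, and this handle contains $v$. This contradiction proves the claim.

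*Many representatives lie on the witness.* For each $v\in V_i$, fix one vertex given by the claim. These vertices are distinct. Let $X_i$ consist of those that become representatives.

A handle has at most $RD$ vertices. So $|X_i|$ is a sum of independent indicator variables, one for each handle, with mean at least
$$
\frac{|V_i|}{RD}\ge\frac{2|X_{i-1}|}{\Lambda}\ge8 .
$$
The variance is at most the mean. By Chebyshev's inequality, $|X_i|\ge|X_{i-1}|/\Lambda$ with probability at least $1/2$.

*The radii telescope.* With probability at least $(4b)^{-b}$, all of these events occur in all $b$ stages. Then $X_b$ is nonempty, and its members are within distance $r$ of $u$.

The members of $X_i$ lie in different subtrees rooted at depth $f_i$. For $i<b$, a vertex of $U_{i+1}$ has at least two of them in its subtree, so $d_{i+1}<f_i$. With $d_{b+1}=0$, we get
$$
\sum_{i=1}^br_i\le\sum_{i=1}^b\Bigl(d_{i-1}-d_{i+1}+\frac rb\Bigr)\le d_0+d_1+r\le3r .
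$$
Hence the trial succeeds. Since $b=O(\log^{1/6}k)$, we have $(4b)^{-b}\ge1/k$ for large $k$. So all $kn$ trials fail with probability at most $e^{-n}$. ∎

*Proof of Lemma 4.2.* Suppose first that $2^a\le L$, which includes the case $a=1$. FindTree looks for a vertex that has $2^a$ members of $Y$ within distance $aL$ in $H$, and returns a breadth-first tree pruned to them. This tree has time $aL+L$. Since $M_a\ge2^a$, the search succeeds whenever a witness exists.

Otherwise, let $j$ be the least index with $m_j\ge2^a$. Then $1\le j\le p$, because $m_0=L$ and $m_p\ge2^B$. FindTree runs $\mathrm{Grow}_j(H,Y,u,aL)$ for every vertex $u$ of $H$ and returns any tree found. From $m_{j-1}<2^a$ we get $b^j\le ab$ and $m_j\le2^{ab}$. Therefore $q_j(aL)=O(abL)$ and
$$
N_j\le2^{ab(1+29pb)}\le2^{\mu a}=M_a.
$$
The claims now follow from Lemma 4.3. ∎

## C Analysis of LevelClimb

### C.1 The length of the schedule

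We first bound the number of steps, and then the length and congestion of the links.

**Lemma C.1.** *Sweep performs at most $3\lambda B^2$ steps.*

*Proof.* Give each token a *value* as follows.

- A token that is active for step $t$, with home $w$, has value $2^{t+B\,\mathrm{lev}(w)}$.
- A climbing token keeps the value it had when it started to climb.
- A leader with home $w$ that started waiting at scale $a$ in step $t$ has value $2^{t+a+B\,\mathrm{lev}(w)}$.
- All other waiting tokens have value $0$.

The total value never increases. A packed tree of scale $a$ replaces $2^a$ active tokens by a leader whose value is $2^a$ times the least of their values. If this happens in step $t$, the leader is active again by step $t+a$.

A token that starts a climb of gain $\Delta$ in step $t$ needs $\Delta$ executions of Thin. Unless it is deleted, it is active again by step $t+B\Delta$, and the level of its home has then decreased by $\Delta$. Deleting a token cannot increase the total either.

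The initial total is at most $k\,2^{1+B\Phi}$. The home of an active token is never $s$, so its level is nonnegative. Hence no token is active after step $1+\log k+B\Phi$. A token waits or climbs for at most $B(\Phi+B+1)$ consecutive steps. Since $\log k\le B^2$, the number of steps is at most
$$
1+B^2+B\Phi+B(\Phi+B+1)\le3\lambda B^2. \qquad ∎
$$

**Lemma C.2.** *At all times, every link has at most $4\lambda\theta$ edges, and every vertex lies on $O(\lambda\theta)$ links.*

*Proof.* The gains of all climbs of one token sum to at most $\Phi+B+1\le2\Phi$. Their paths therefore have at most $2\Phi L\le4\lambda\theta$ edges in total. This proves the first claim.

Let $U$ be the set of vertices on the paths of all climbs started so far. The same calculation gives $|U|\le4k\Phi L\le4k^3$. Outside $U$ we have $\psi_v=1$.

*Starting climbs.* In Route, the conditioned distributions put expected load at most $8\nu L$ on every vertex. A climbing option has total load at most $(\Delta L+1)2^{-\Delta}\le L$. By Lemma 3.1, the climbs that start in one step and pass through a vertex $v$ satisfy
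$$
\sum2^{-\Delta}\le8\nu L+2L\le9\nu L.
$$
We have $\sigma\Delta\ge\Delta+\sigma-1$ and $2^{\sigma-1}=2^\nu2^{\nu-1}\ge4B\nu$. So these climbs multiply $\psi_v$ by at most
$$
\exp\Bigl(\sum2^{-\sigma\Delta}\Bigr)\le\exp(3L/B).
$$

*Thinning.* Aborting a climb does not increase $\Psi$. Consider a pair of tokens with counters $\gamma_1$ and $\gamma_2$, and imagine that its survivor is chosen by a fair coin.

If only the path of the $i$-th token contains $v$, the expected new contribution of the pair to $\psi_v$ is the factor
$$
\tfrac12(1+2^{1-\gamma_i})+\tfrac12=1+2^{-\gamma_i}.
$$
If both paths contain $v$, it is
$$
1+2^{-\gamma_1}+2^{-\gamma_2}\le(1+2^{-\gamma_1})(1+2^{-\gamma_2}).
$$
So $\Psi$ does not increase in expectation, and the better of the two alternatives does not increase it.

*Conclusion.* A vertex has $\psi_v=1$ just before it enters $U$. By induction, $\sum_{v\in U}\psi_v\le|U|\exp(3Lt/B)$ throughout step $t$. Lemma C.1 and (1) now give
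$$
\psi_v\le4k^3\exp(18\lambda\theta).
$$
Each completed climb through $v$ contributes a factor $2$ to $\psi_v$, and $\log k\le\theta$. Hence $O(\lambda\theta)$ completed climbs pass through $v$. Every nontrivial link is a concatenation of completed climbs of its own token, and the anchors are distinct. The second claim follows. ∎

*Proof of Lemma 5.2.* Lemma C.1 bounds the number of steps.

*Feasibility.* Sweep maintains the following invariant: if $s$ and the homes of all existing tokens are informed at the start of the current schedule, then the schedule informs $K$.

The invariant holds initially. Deleting duplicates, Pack and Route do not change the set of homes. Merge informs the homes of the tokens it deletes from homes of tokens it keeps.

In Thin, part (a) makes the invariant true with anchors in place of homes for the climbing tokens. Part (b) preserves this form by Lemma 3.3, and part (c) restores the original form. When no token is left, the schedule informs $K$ from $s$ alone.

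*The cost of Merge.* Consider one execution at scale $a$. The trees are disjoint, so their leaders inform them in $O(abL)$ rounds. The tokens that chose scale $a$ in Route did so during the last $a$ steps, and no tree has left $\mathcal F_a$ since then. Their distributions have congestion at most $8\nu aL$ in total. By Lemma 3.2 and $\nu\le b$, the execution costs $O(abL)$ rounds.

There are at most $3\lambda B^2/a$ executions at each of fewer than $\nu$ scales. Since $\nu b\le\lambda$ and $BL\le2\theta$, their total cost is
$$
O(\nu b\lambda B^2L)=O(\lambda^2B\theta).
$$

*The cost of Thin.* Parts (a) and (c) cost $O(\lambda\theta)$ rounds by Lemmas C.2 and 3.2. For $\theta=\mathrm{OPT}$, part (b) costs $O(\sigma\theta)=O(\lambda\theta)$ rounds by Lemma 3.3. There are at most $3\lambda B$ executions, so their total cost is also $O(\lambda^2B\theta)$. ∎

### C.2 A stuck sweep gives a separating hyperplane

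*Proof of Lemma 5.3.* Let $Y$ be the set of active homes when Route finds its linear program infeasible. By linear programming duality, we can compute prices $c_v\ge0$ with $\sum_vc_v=1$ such that
$$
\sum_{w\in Y}d_w>8L .
$$
Here $d_w$ is the least price of an option of the token at $w$, and the price of an option is $\sum_vc_v\cdot(\text{its load on }v)$. Options exist and their loads are at most $1$, so $d_w\le1$. Put $d_v=0$ for $v\notin Y$, and define
$$
g_v=(d_v-3Lc_v)\,2^{\mathrm{lev}(v)} .
$$
The linear program depends on $y$ only through the levels, so $g$ has bit size polynomial in $n$. By (1), $\|g\|_2\le2^\Phi(k+3L)\le4k^2$.

*The current weights.* Every vertex satisfies $y_v2^{\mathrm{lev}(v)}\le1$. A vertex $w\in Y$ differs from $s$ and is either a terminal or the target of a climb. If $\mathrm{lev}(w)<\Phi$, then $y_w2^{\mathrm{lev}(w)}>1/2$ by the definition of levels. If $\mathrm{lev}(w)=\Phi$, then $w$ cannot be a target, so it is a terminal and $y_w2^{\Phi}\ge1$. Hence
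$$
g\cdot y>4L-3L\ge1.
$$

*Options along the optimal tree.* Now assume that $\theta=\mathrm{OPT}$ and that no call of FindTree erred. For $w\in Y\cap V(T^*)$ and an ancestor $v$ of $w$ in $T^*$, possibly $w$ itself, let
$$
\delta(v,w)=\lfloor\tau(w)/L\rfloor-\lfloor\tau(v)/L\rfloor\ge0 .
$$
Then $\chi_w=2^{-\lambda\delta(v,w)}\chi_v$. The tree path between $v$ and $w$ has at most $\tau(w)-\tau(v)<(\delta(v,w)+1)L$ edges.

Say that $v$ *stops* $w$ if at least one of the following holds:

(i) $\mathrm{lev}(w)-\mathrm{lev}(v)\ge\delta(v,w)+1$;

(ii) for some scale $a$, we have $v\in V(\mathcal F_a)$ and the tree path from $w$ to $v$ has at most $aL$ edges.

The source satisfies (i), because $\delta(s,w)\le B$. Let $P_w$ be the tree path from $w$ to the first ancestor that stops it. If this ancestor satisfies (i), we regard $P_w$ as a climbing option. Otherwise we regard it as a waiting option.

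Let $\omega_w\le1$ be the load that this option puts on each of its vertices. For every $v\in P_w$,
$$
\omega_w\,2^{\mathrm{lev}(w)}\le2^{\delta(v,w)}\,2^{\mathrm{lev}(v)} . \tag{2}
$$
This is immediate if $v$ violates (i). If $v$ satisfies (i), then it is the target of $P_w$, and $\omega_w=2^{\mathrm{lev}(v)-\mathrm{lev}(w)}$.

We have $d_w\le\omega_w\sum_{v\in P_w}c_v$, and $\chi$ vanishes outside $T^*$. So (2) gives
$$
\sum_{w\in Y}d_w2^{\mathrm{lev}(w)}\chi_w\le\sum_{v\in V(T^*)}c_v2^{\mathrm{lev}(v)}\chi_v\,S(v),
\qquad\text{where}\quad
S(v)=\sum_{w:\,v\in P_w}2^{-(\lambda-1)\delta(v,w)} .
$$
To prove $g\cdot\chi\le0$, it remains to show that $S(v)\le3L$.

*The discounted load of a vertex.* Fix $v$ and an integer $\delta\ge0$. Consider the vertices $w\ne v$ with $v\in P_w$ and $\delta(v,w)=\delta$. Each lies in the subtree of a child $u$ of $v$ with
$$
\tau(v)<\tau(u)\le\tau(w)<\tau(v)+(\delta+1)L .
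$$
The vertex $v$ makes one call per round, so there are at most $(\delta+1)L$ such children.

Fix one of them, $u$, and let $a$ be the least scale with $a\ge\min\{\delta+1,B\}$. The tree paths from $u$ to the vertices $w$ under consideration in its subtree have at most $\min\{(\delta+1)L,\theta\}\le aL$ edges. They avoid $V(\mathcal F_a)$, since otherwise (ii) would have stopped $w$ before $v$. Their union is thus a tree in $G-V(\mathcal F_a)$ of height at most $aL$, with at most $\theta$ children at each vertex.

In the current step, the last call of FindTree at scale $a$ failed on the graph $G-V(\mathcal F_a)$ and a superset of $Y$. That call did not err. Hence fewer than $M_a$ of the vertices $w$ lie in the subtree of $u$.

For $\delta=0$ we have $a=1$ and $M_1=2$, so these vertices contribute at most $L$ to $S(v)$. For $\delta\ge1$ we have $a\le4\delta$ and $\delta+1\le2^\delta$. As $\lambda=4\mu+3$, the contribution is at most
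$$
2^\delta L\cdot2^{4\mu\delta}\cdot2^{-(\lambda-1)\delta}=2^{-\delta}L .
$$
Adding the possible term $w=v$ gives $S(v)\le1+L+L\le3L$. ∎

### C.3 Proof of the main theorem

*Proof of Theorem 1.1.* There are fewer than $k$ guesses and at most $17nk^4$ sweeps per guess. By Lemma C.1, each sweep solves polynomially many linear programs and makes polynomially many calls to FindTree and Lemmas 3.1–3.3.

An update of $y$ adds a vector of bit size polynomial in $n$ and then clips the coordinates to $\mathcal Q$. So $y$ keeps polynomial bit size, and the expected running time is $n^{O(p)}$. By Lemma 5.2, every schedule produced is feasible.

By Section 3, we may assume that $k$ is large and $\mathrm{OPT}<k$. Consider the guess $\theta=\mathrm{OPT}$. It makes $n^{O(1)}$ calls to FindTree. With probability at least $1-n^{O(1)}e^{-n}\ge1-1/n$, none of them errs. Assume this.

After a stuck sweep, Lemma 5.3 gives $g\cdot(y-\chi)\ge1$, and therefore
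$$
\Bigl\|y-\frac{g}{\|g\|_2^2}-\chi\Bigr\|_2^2
\le\|y-\chi\|_2^2-\frac1{\|g\|_2^2}
\le\|y-\chi\|_2^2-\frac1{16k^4}.
$$
Projection onto $\mathcal Q$ does not increase the distance to $\chi\in\mathcal Q$. Initially $\|y-\chi\|_2^2\le n$, so at most $16nk^4$ sweeps are stuck.

Hence some sweep returns a schedule. By Lemma 5.2, its length is
$$
O(\lambda^2B)\cdot\mathrm{OPT}=O(B^{1+4/p})\cdot\mathrm{OPT}=O(\log^{1/2+2/p}k)\cdot\mathrm{OPT}. \qquad ∎
$$

*Proof of Corollary 1.2.* For multicast and broadcast, take $p=\max\{3,\lceil2/\epsilon\rceil\}$ in Theorem 1.1.

For gossip, fix any vertex $s$. Every gossip schedule broadcasts the message of $s$, so the gossip optimum is at least the broadcast optimum from $s$. Running a broadcast schedule backwards collects all messages at $s$, and running it forwards then distributes them. This loses a factor of two. ∎
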